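# Query-to-Communication Lifting for BPP, Independent of Input Length

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be an $n$-bit boolean function with randomized query complexity $q$. We show that composing $f$ with an index gadget of size $m$ gives randomized communication complexity $\Theta(q\log m)$ once $m\ge Cq^{2+\varepsilon}$, however large $n$ is. We also prove a lifting theorem for every gadget of discrepancy at most $q^{-25}/C$. Previous randomized lifting theorems required the gadget size, or the inverse discrepancy, to be a large polynomial in $n$.

## 1 Introduction

A lifting theorem shows that a function that is hard for decision trees becomes hard for two-party protocols when each input bit is split between the players by a *gadget*. Göös, Pitassi, and Watson [GPW17] proved the first such theorem for bounded-error randomized computation. Later work extended it to many other gadgets (Table 1), but the gadget always had to grow with the number $n$ of input bits. We show that it only has to grow with the query complexity $q\le n$.

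| Reference | Class | Gadget | Requirement |
|---|---|---|---|
| [GPW17] | BPP | index of size $m$ | $m=n^{256}$ |
| [CFK+21] | P, BPP | $b$ bits, discrepancy $2^{-\Omega(b)}$ | $b\ge C\log n$ |
| [MM22] | P, BPP | discrepancy $2^{-\Delta}$ | $\Delta\ge C\log n$ |
| [LMM+22] | P | index of size $m$ | $m\ge n^{1+\varepsilon}$ |
| **Theorem 1** | BPP | index of size $m$ | $m\ge Cq^{2+\varepsilon}$ |
| **Theorem 2** | BPP | discrepancy $2^{-\Delta}$ | $\Delta\ge 25\log q+C$ |

*Table 1: Lifting theorems that hold for every outer function.*

### 1.1 Our results

We write bits as $\pm1$ and take logarithms in base 2. Given a possibly partial boolean function $f$ on $\{\pm1\}^n$ and a gadget $g\colon\mathcal X\times\mathcal Y\to\{\pm1\}$, the problem $f\circ g^n$ gives Alice $x\in\mathcal X^n$ and Bob $y\in\mathcal Y^n$, and asks for $f(g(x_1,y_1),\dots,g(x_n,y_n))$. The index gadget $\mathrm{Ind}_m\colon[m]\times\{\pm1\}^m\to\{\pm1\}$ is $\mathrm{Ind}_m(x,y)=y_x$.

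Let $\mathsf{BPP}^{\mathsf{dt}}$ and $\mathsf{BPP}^{\mathsf{cc}}$ denote randomized query complexity and public-coin communication complexity with error $1/3$. Throughout, $q:=\mathsf{BPP}^{\mathsf{dt}}(f)\ge1$, and $C$ is a large absolute constant.

**Theorem 1 (Index gadget).** *For every $n$, every $f$, and every $m\ge Cq^2$,*
$$\Omega\big(q\log(m/q^2)\big)\ \le\ \mathsf{BPP}^{\mathsf{cc}}(f\circ\mathrm{Ind}_m^n)\ \le\ O(q\log m).$$
*In particular, for fixed $\varepsilon>0$ and $m\ge Cq^{2+\varepsilon}$, the complexity is $\Theta(q\log m)$.*

The discrepancy of $g$ under a product distribution is the maximum of $|\mathbf E[g(x,y)1_A(x)1_B(y)]|$ over rectangles $A\times B$.

**Theorem 2 (General gadgets).** *Suppose $g$ has discrepancy at most $2^{-\Delta}$ under some product distribution, where $\Delta\ge25\log q+C$. Then*
$$\mathsf{BPP}^{\mathsf{cc}}(f\circ g^n)\ \ge\ \Omega(q\Delta).$$

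### 1.2 What is gained?

**Gadget size.** Since $q\le n$, Theorem 1 lowers the exponent in [GPW17] from $256$ to $2+\varepsilon$ for every $f$. The gain is larger when $q\ll n$: polylogarithmic query complexity needs only a polylogarithmic gadget.

Manor and Meir [MM22] ask whether their requirement $\Delta\ge C\log n$ is necessary. For randomized protocols, Theorem 2 relaxes it whenever $q=n^{o(1)}$.

**Related work.** For *deterministic* protocols, index gadgets that scale with the query complexity appear in [GKRS19, LMM+22], and such theorems are called *graduated*. To our knowledge, ours are the first graduated theorems for BPP. Constant-size gadgets are known to lift approximate degree [She11] and the classical adversary bound [ABK21], but these measures can be far below $q$.

**Borrowed ideas.** Blockwise density comes from [GLM+16]. The random walk, the density-restoring partition, and the potential argument come from [GPW17]. Restoring density for both players follows [CFK+21]. Lemma 5 is a form of the level-$d$ inequality of Keller, Lifshitz, and Marcus [KLM23]. Fei, Minzer, and Wang [FMW25] combined inequalities of this kind with density restoration for a specific streaming problem.

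**What remains open.** We do not obtain one constant-size gadget that works for all $f$. Our exponent $2$ also falls short of the exponent $1$ known for deterministic protocols. Section 5 shows where the method stops.

## 2 Reformulation

As in [GPW17], we prove a statement about transcripts that does not mention $f$. We first have to change the input distribution.

### 2.1 Balanced slices

Write $G:=g^n$. The simulation of [GPW17] runs the protocol on a uniform input from the slice $G^{-1}(z)$. This is unsuitable when $n\gg m$, because Bob's input alone then reveals information about $z$. For instance, the majority of his $nm$ bits distinguishes $z=(+1)^n$ from $z=(-1)^n$. We use distributions under which neither player alone learns anything.

**Definition.** A *source* for $g$ consists of distributions $\mu$ on $\mathcal X$ and $\nu$ on $\mathcal Y$, and two functions $\Gamma_{+1},\Gamma_{-1}$ from $\operatorname{supp}\mu\times\operatorname{supp}\nu$ to $[0,3]$, such that:

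- $\Gamma_s$ vanishes outside $g^{-1}(s)$;
- every row of $\Gamma_s$ has $\nu$-mean $1$, and every column has $\mu$-mean $1$.

Put $K_s:=\Gamma_s-1$. The *norm* $\lambda$ of the source is the larger of the operator norms of the two kernels $K_s\colon L^2(\nu)\to L^2(\mu)$.

We discard all points outside the supports of $\mu$ and $\nu$. A source defines a distribution supported on each slice $G^{-1}(z)$:
$$P_z(x,y):=\prod_{i=1}^n\mu(x_i)\,\nu(y_i)\,\Gamma_{z_i}(x_i,y_i).$$

**The signed index source.** Let $M:=\lfloor m/2\rfloor$. Alice holds a uniform pair $(j,\sigma)\in[M]\times\{\pm1\}$, Bob holds a uniform $y\in\{\pm1\}^M$, and $\Gamma_s:=1+s\sigma y_j$. This is a source for the gadget $\sigma y_j$ familiar from pattern matrices [She11]. That gadget is the restriction of $\mathrm{Ind}_m$ to strings of the form $(y,-y)$, padded by one bit if $m$ is odd.

For other gadgets we use the following lemma, proved in Section 4.4.

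**Lemma 3 (Balancing).** *If $g$ has discrepancy at most $\delta$ under a product distribution, and $\delta$ is below an absolute constant, then $g$ has a source of norm at most $3\delta^{1/4}$.*

### 2.2 The reformulation

**Theorem 4.** *For every $\eta\in(0,1)$ there is a constant $C_\eta$ such that the following holds for all $n$, all $c\ge1$, and all $r\ge9$. Fix a source, and assume one of the following:*

- *(a) it is the signed index source, and $M\ge C_\eta rc^2$;*
- *(b) its norm satisfies $\lambda\le1/(C_\eta r^2c^5)$.*

*Then for every deterministic protocol $\Pi$ of cost at most $c$, there is a randomized decision tree of cost at most $C_\eta c/\log r$ that outputs a transcript or $\bot$. On every input $z$, its output is $\eta$-close in total variation to the transcript of $\Pi$ on $(x,y)\sim P_z$. Every transcript it outputs has positive probability under $P_z$.*

To deduce Theorems 1 and 2, take $\eta=1/10$ and a randomized protocol for $f\circ g^n$ of cost $c$. On input $z$, draw a deterministic protocol $\Pi$ from it, sample a transcript using Theorem 4, and return that transcript's answer.

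The distribution $P_z$ is supported on $G^{-1}(z)$ and does not depend on $\Pi$. So the error is at most $1/3+\eta<1/2$. After a constant number of repetitions we get
$$q=O(c/\log r)\tag{1}$$
whenever Theorem 4 applies. It remains to choose $r$.

- **Theorem 1.** The upper bound follows by simulating a decision tree. For the lower bound, let $t:=m/q^2\ge C$ and $r:=\sqrt t$. We may assume $c\le q\log t$. Then $rc^2\le m\,t^{-1/2}\log^2t$, so (a) holds for large $C$. Now (1) gives $c=\Omega(q\log t)$.
- **Theorem 2.** Lemma 3 gives $\lambda\le3\cdot2^{-\Delta/4}$. Let $r:=2^{\Delta/100}$. We may assume $c\le q\Delta\le2^{\Delta/25}\Delta$. Then $r^2c^5\le2^{0.22\Delta}\Delta^5$, so (b) holds for large $C$. Now (1) gives $c=\Omega(q\Delta)$.

### 2.3 Extensions

The same argument applies to search problems. Protocols of error $\beta$ are then bounded in terms of the query complexity at error $\beta+\eta$, with constants depending on $\eta$. By the last sentence of Theorem 4, the simulation also preserves one-sided error and zero error. So Theorems 1 and 2 hold for RP and ZPP as well.

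## 3 Simulation

We now prove Theorem 4. By doubling $c$ and adjusting $C_\eta$, we may assume that the players alternate, sending one bit per turn for exactly $c$ turns.

### 3.1 Overview

The decision tree keeps a distribution for each player and treats the two as independent. It samples each message from the speaker's distribution. When the speaker's input becomes too predictable on some blocks, the tree fixes those blocks, queries the corresponding bits of $z$, and reweights the listener's distribution to agree with them. This much follows [GPW17, CFK+21].

The analysis is different. Earlier proofs control each set $S$ of blocks separately, and then sum over the roughly $n^{|S|}$ sets of each size. We control all sets at once through a weighted $L^2$ norm, whose bound depends only on how much has been communicated.

Two further ideas are needed. For general gadgets, reweighting can destroy density, but we show that it barely changes our norm. For the index gadget, we reach exponent $2$ by bounding the errors along an entire run at once.

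### 3.2 Tools

Let $(\Omega,\mu)$ be a finite probability space. A *density* on $\Omega^J$ is a nonnegative function $\varphi$ of mean $1$ under $\mu^J$. We write $x\sim\varphi$ for a sample from $\varphi\cdot\mu^J$, and $\varphi_S$ for the marginal density on $S\subseteq J$. The density is *$r$-dense* if $\varphi_S\le r^{|S|}$ everywhere, for all $S$.

Every function on $\Omega^J$ has an orthogonal (Efron–Stein) decomposition $\varphi=\sum_{S\subseteq J}\varphi^{=S}$. Here $\varphi^{=S}$ depends only on the coordinates in $S$ and has mean zero in each of them. In particular, $\varphi_S=\sum_{T\subseteq S}\varphi^{=T}$. For $R\ge1$, define the norm
$$\|\varphi\|_{(R)}^2:=\sum_{S\subseteq J}R^{-|S|}\,\|\varphi^{=S}\|_2^2 .$$
It does not increase when we pass to a marginal or increase $R$.

**Lemma 5 (Level inequality).** *Let $d\ge1$. If $\varphi$ is an $r$-dense density with $\varphi\le2^d$, then $\|\varphi\|_{(2rd)}\le2$.*

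A short proof is in Section 4.3. The only outside result we rely on is hypercontractivity on the uniform cube [O'D14, Chapters 9–10]. For $F\colon\{\pm1\}^N\to\mathbb R$ and $1\le p\le2\le k$, it states that
$$\sum_T(p-1)^{|T|}\hat F(T)^2\le\|F\|_p^2,\qquad \|F\|_k^2\le\sum_T(k-1)^{|T|}\hat F(T)^2.\tag{2}$$
Suppose $0\le F\le2^d$ with $d\ge1$, and take $p=1+1/d$. Then $\mathbf E F^p\le2\,\mathbf EF$, so
$$\sum_Td^{-|T|}\hat F(T)^2\le4\,(\mathbf EF)^{2/p}.\tag{3}$$

### 3.3 Density-restoring partition

We use the partition of [GPW17], stated for densities. Given a density $\varphi$ on $\Omega^J$, repeat the following for $i=1,2,\dots$ until no mass remains.

1. Let $\pi_i$ be the remaining mass, and let $\varphi^{\ge i}$ be $\varphi$ conditioned on the remaining points.
2. Choose a maximal $I\subseteq J$, possibly empty, such that $\varphi^{\ge i}_I(\alpha)\ge r^{|I|}$ for some $\alpha$.
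3. Remove the remaining points with $x_I=\alpha$. They form part $i$, with *label* $(I,\alpha)$.

**Lemma 6.** *Let $\varphi^i$ be the marginal on $J\setminus I$ of $\varphi$ conditioned on part $i$. Then $\varphi^i$ is $r$-dense, and $\max\varphi^i\le r^{-|I|}\max\varphi/\pi_i$. If $i$ is the part containing $x\sim\varphi$, then $\mathbf E\log(1/\pi_i)\le\log e$.*

*Proof.* We have $\varphi^i(\cdot)=\varphi^{\ge i}(\alpha,\cdot)/\varphi^{\ge i}_I(\alpha)$ and $\varphi^{\ge i}\le\varphi/\pi_i$. This gives the bound on the maximum.

If $\varphi^i_T(\beta)>r^{|T|}$ for a nonempty $T$, then $\varphi^{\ge i}_{I\cup T}(\alpha,\beta)>r^{|I\cup T|}$. This contradicts the maximality of $I$.

Finally, we can sample $i$ by drawing a uniform $u\in(0,1]$ and requiring $\pi_{i+1}<u\le\pi_i$. Then $\log(1/\pi_i)\le\log(1/u)$, which has mean $\log e$. ∎

### 3.4 The simulation

Set $d:=32c/\eta$ and $R:=4rd$. The tree maintains a density $\varphi$ on $\mathcal X^n$, a density $\psi$ on $\mathcal Y^n$, a set $J$ of *free* blocks, and two counters $B$ and $U$. Initially $\varphi=\psi=1$, $J=[n]$, and $B=U=0$. To *abort* means to output $\bot$.

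> **Alice's turn.**
>
> 1. Sample the bit that Alice sends on $x\sim\varphi$. Let $p$ be its probability, and condition $\varphi$ on it.
> 2. Compute the density-restoring partition of $\varphi_J$. Sample a part $i$ according to $\varphi$, and condition $\varphi$ on it. Let $(I,\alpha)$ be its label.
> 3. Add $\log(1/p)+\log(1/\pi_i)+1$ to $B$. Abort if $B>d$.
> 4. Query $z_I$. Put $\Gamma(y):=\prod_{l\in I}\Gamma_{z_l}(\alpha_l,y_l)$ and $W:=\mathbf E_{y\sim\psi}\Gamma(y)$. Add $(1-W)_+$ to $U$. Abort if $U>\eta/4$.
> 5. Replace $\psi$ by $\psi\Gamma/W$, and $J$ by $J\setminus I$.
> 6. In case (b) only, abort if $\|\psi_J\|_{(R)}>3$.

Bob's turns are symmetric, with one exception. In case (a) he uses the trivial partition, which has one part and $I=\emptyset$. After $c$ turns, the tree outputs the bits sampled in step 1.

The *outcome* $\omega$ of a turn is the pair (bit, part). We regard it as an event on the speaker's input, and call it *affordable* if it passes step 3.

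Fix $z$ from now on. A *node* $v$ is a sequence of outcomes that occurs with probability $Q(v)>0$ and causes no abort. It is *final* if it has length $c$. We write $\varphi_v,\psi_v,J_v$ for the state at $v$, and $W_v$ for the product of the values $W$ on the way to $v$. By step 4,
$$W_v\ge1-U\ge1-\eta/4.\tag{4}$$

### 3.5 Efficiency: Number of queries

**Lemma 7.** *The tree makes at most $\min\{d,\,2d/\log r\}$ queries. At every node, $\varphi_J\le2^d$ and $\psi_J\le2^d$. The probability of aborting in step 3 is at most $\eta/8$.*

*Proof.* Let $D:=\log\max\varphi_J+\log\max\psi_J$. Both terms are nonnegative. We claim that at every node
$$D+(n-|J|)\log(r/3)\le B\le d.$$

By Lemma 6, the speaker's term grows in one turn by at most $\log(1/p)+\log(1/\pi_i)-|I|\log r$. The listener's term grows by at most $|I|\log3+1$, because $\Gamma\le3^{|I|}$ and $W\ge1/2$. The claim follows by induction.

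The speaker's new term is nonnegative even if the turn later aborts. So every affordable outcome satisfies $(n-|J|+|I|)\log(r/3)\le d$, where $J$ is the free set before the turn. Since $\log(r/3)\ge\max\{1,\tfrac12\log r\}$, the query bound follows.

Each turn adds at most $1+\log e+1<4$ to $B$ in expectation. Markov's inequality gives $\Pr[B>d]\le4c/d=\eta/8$. ∎

### 3.6 Correctness: Transcript distribution

Let $X_v$ be the intersection of Alice's outcomes along $v$, and let $Y_v$ be the intersection of Bob's. Define
$$L_v:=\mathop{\mathbf E}_{x\sim\varphi_v,\ y\sim\psi_v}\ \prod_{i\in J_v}\Gamma_{z_i}(x_i,y_i).$$

**Lemma 8.** *For every node $v$ and all $x,y$,*
$$1_{X_v}(x)\,1_{Y_v}(y)\prod_{i\notin J_v}\Gamma_{z_i}(x_i,y_i)=Q(v)\,W_v\,\varphi_v(x)\,\psi_v(y).\tag{5}$$
*Consequently, $P_z(X_v\times Y_v)=Q(v)W_vL_v$.*

*Proof.* At the root, both sides of (5) equal $1$. A turn of Alice with outcome $\omega$ multiplies the left side by $1_\omega(x)\Gamma(y)$, since $x_I=\alpha$ on $\omega$. The new densities satisfy $\varphi1_\omega=\Pr[\omega]\,\varphi'$ and $\psi\Gamma=W\psi'$, so the right side changes by the same factor. Bob's turns are symmetric.

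For the consequence, multiply (5) by $\prod_{i\in J_v}\Gamma_{z_i}(x_i,y_i)$ and average over $\mu^n\times\nu^n$. ∎

The main work is the next lemma, which we prove in Section 4.

**Lemma 9 (Likelihood lemma).** *In both cases of Theorem 4, if $C_\eta$ is large enough, then:*

- *(i) $L_v\ge1-\eta/4$ at every final node $v$;*
- *(ii) the probability of aborting in step 4 or step 6 is at most $\eta/4$.*

*Proof of Theorem 4.* The cost bound is Lemma 7. By (4), Lemma 8, and Lemma 9(i), every final node satisfies
$$P_z(X_v\times Y_v)\ge(1-\eta/2)\,Q(v).$$
These rectangles are pairwise disjoint, and on each of them $\Pi$ produces the transcript that the tree outputs at $v$. So the $P_z$-probability of any transcript is at least $1-\eta/2$ times the probability that the tree outputs it. This proves the claim about supports.

The tree aborts with probability at most $\eta/8+\eta/4\le\eta/2$. Hence the total variation distance is at most $\eta$. ∎

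## 4 The Likelihood Lemma

### 4.1 General gadgets

Assume (b). At every node, the next listener's marginal on $J$ is $r$-dense and at most $2^d$, by Lemmas 6 and 7. So its $(R/2)$-norm is at most $2$, by Lemma 5. The next speaker's marginal has $(R)$-norm at most $3$, by step 6.

In this subsection, $\varphi$ and $\psi$ denote the marginals on $J$. Write $K_S:=\bigotimes_{i\in S}K_{z_i}$. This kernel has operator norm at most $\lambda^{|S|}$ and entries of magnitude at most $2^{|S|}$. It has mean zero in each of its variables.

**Proof of (i).** Expand $\prod_i(1+K_{z_i})$ and apply Cauchy–Schwarz. Using $\lambda R\le1$, we get
$$|L_v-1|=\Big|\sum_{S\ne\emptyset}\langle\varphi^{=S},K_S\psi^{=S}\rangle\Big|\le\lambda R\,\|\varphi\|_{(R)}\|\psi\|_{(R)}\le6\lambda R\le\eta/4.$$

**Proof of (ii).** Consider a turn of Alice. Let $J':=J\setminus I$, and let $\tilde\psi$ be the marginal of $\psi\Gamma$ on $J'$. Thus $\tilde\psi$ has mean $W$, and Bob's new marginal is $\tilde\psi/W$. Define
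$$\mathrm{err}:=\|\tilde\psi-\psi_{J'}\|_{(R)}$$
if the outcome is affordable, and $\mathrm{err}:=0$ otherwise. Bob's turns are treated symmetrically.

**Claim 10.** *Conditioned on the current node, $\mathbf E[\mathrm{err}^2]\le48\lambda dR^{3/2}$.*

*Proof.* For disjoint $S,T\subseteq J$, put
$$H_{S,T}(x_S,y_T):=\mathbf E_{y_S\sim\nu^S}\big[K_S(x_S,y_S)\,\psi^{=S\cup T}(y_S,y_T)\big].$$
Expanding $\Gamma=\sum_{S\subseteq I}K_S(\alpha_S,\cdot)$ gives
$$\tilde\psi-\psi_{J'}=\sum_{\emptyset\ne S\subseteq I}\ \sum_{T\subseteq J'}H_{S,T}(\alpha_S,\cdot).$$
For each $S$, the inner sum is an Efron–Stein decomposition. Define
$$\Phi_S(x_S):=\sum_{T\subseteq J\setminus S}R^{-|T|}\|H_{S,T}(x_S,\cdot)\|_2^2,\qquad N_S:=\sum_{T\subseteq J\setminus S}R^{-|T|}\|\psi^{=S\cup T}\|_2^2.$$

Generate the outcome from a single sample of Alice's input, whose free part is $x\sim\varphi$. Then $x_I=\alpha$. An affordable outcome has $|I|\le d$, so $\sum_{\emptyset\ne S\subseteq I}d^{-|S|}\le e-1<2$. By the triangle inequality and Cauchy–Schwarz,
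$$\mathrm{err}^2\le\Big(\sum_{\emptyset\ne S\subseteq I}\sqrt{\Phi_S(x_S)}\Big)^2\le2\sum_{\emptyset\ne S\subseteq J}d^{|S|}\Phi_S(x_S).\tag{6}$$
The right side no longer depends on $I$.

The operator norm bound gives $\mathbf E_\mu\Phi_S\le\lambda^{2|S|}N_S$, and the entrywise bound gives $\max\Phi_S\le4^{|S|}N_S$. Together they imply $\|\Phi_S\|_2\le(2\lambda)^{|S|}N_S$. Also, $\|\varphi_S\|_2\le R^{|S|/2}\|\varphi\|_{(R)}\le3R^{|S|/2}$. Therefore
$$\mathbf E_{x\sim\varphi}\Phi_S(x_S)\le\|\varphi_S\|_2\|\Phi_S\|_2\le3(2\lambda\sqrt R)^{|S|}N_S.$$

Put $\kappa:=2\lambda d\sqrt R$. Assumption (b) gives $\kappa R\le1$. Take expectations in (6) and group the terms by $V=S\cup T$:
$$\mathbf E[\mathrm{err}^2]\le6\sum_{S\ne\emptyset}\kappa^{|S|}N_S=6\sum_VR^{-|V|}\big((1+\kappa R)^{|V|}-1\big)\|\psi^{=V}\|_2^2.$$
By convexity, $(1+t)^k-1\le t2^k$ for $t\in[0,1]$ and integers $k\ge0$. So the last expression is at most $6\kappa R\|\psi\|_{(R/2)}^2\le24\kappa R$. ∎

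By Claim 10, the sum of $\mathrm{err}$ over all turns has expectation at most $c(48\lambda dR^{3/2})^{1/2}$. This is $O_\eta\big((\lambda r^{3/2}c^{9/2})^{1/2}\big)$, which (b) makes at most $\eta^2/16$. So with probability at least $1-\eta/4$, the sum is at most $\eta/4$.

In that event neither test fails. Step 4 passes because $|W-1|\le\mathrm{err}$ in every turn. Step 6 passes because
$$\|\tilde\psi/W\|_{(R)}\le\frac{2+1/4}{3/4}=3.$$
This proves Lemma 9 in case (b). ∎

### 4.2 The index gadget

Assume (a), and write $x_i=(j_i,\sigma_i)$. Call a pair $(i,j)\in[n]\times[M]$ a *cell*, and say that $x$ *points to* it if $j_i=j$. We view Bob's input as a point of the cube indexed by cells.

Put $\theta:=r/M$. By choosing $C_\eta$ large, we can make $\theta d^2$ smaller than any given constant depending on $\eta$.

In this case Alice's density changes only by conditioning on her own outcomes. So $\varphi_v$ is uniform on $X_v$, and its marginal on $J_v$ is always $r$-dense. Hence, for every set $T$ of cells in free blocks,
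$$\Pr_{x\sim\varphi_v}[x\text{ points to all of }T]\le\theta^{|T|}.\tag{7}$$

**Proof of (i).** Let $T$ range over sets of cells that lie in distinct free blocks, and put
$$\chi_T(x):=\prod_{(i,j)\in T}\sqrt M\,\sigma_i1[j_i=j].$$
These functions are orthonormal, and $\chi_T$ lies in the Efron–Stein component indexed by the blocks of $T$. Bessel's inequality with Lemma 5, and inequality (3), give respectively
$$\sum_T(2rd)^{-|T|}\langle\varphi_J,\chi_T\rangle^2\le4,\qquad\sum_Td^{-|T|}\widehat{\psi_J}(T)^2\le4.$$
Expanding $\prod_{i\in J}(1+z_i\sigma_iy_{i,j_i})$ and applying Cauchy–Schwarz,
$$|L_v-1|\le\sum_{T\ne\emptyset}M^{-|T|/2}\,|\langle\varphi_J,\chi_T\rangle|\,|\widehat{\psi_J}(T)|\le4\sqrt{2\theta d^2}\le\eta/4.$$

**Proof of (ii).** Only step 4 is relevant, so we must bound $\sum_t(1-W_t)_+$, where $W_t$ is the value of $W$ in turn $t$. Each $W_t$ is an average over Bob's current distribution, which changes from turn to turn. We will compare all these averages with a single uniform $y$. For that $y$, the errors along a run add up to polynomials with small coefficients.

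All nodes in the rest of this proof are non-final. We write $u\preceq v$ if $u$ lies on the path to $v$, including $u=v$.

Consider an outcome $\omega$ at a node $v$. If $\omega$ is an affordable outcome of Alice, let $T_\omega$ be the set of cells that its label points to, and let $\Gamma_\omega$ be the function in step 4. Otherwise put $T_\omega:=\emptyset$ and $\Gamma_\omega:=1$. Let $W_\omega:=\mathbf E_{y\sim\psi_v}\Gamma_\omega(y)$, and define
$$A_v(y):=\mathbf E_\omega\big[1[W_\omega<1]\,(1-\Gamma_\omega(y))\big],\qquad A'_v(y):=\mathbf E_\omega[\Gamma_\omega(y)]-1.$$
The first of these satisfies
$$\mathbf E_\omega(1-W_\omega)_+=\mathbf E_{y\sim\psi_v}A_v(y).\tag{8}$$

Each $\Gamma_\omega$ is a signed sum of the monomials indexed by subsets of $T_\omega$, with constant term $1$. So $A_v$ and $A'_v$ have no constant term, and their Fourier coefficients at $T\neq\emptyset$ have magnitude at most
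$$p_v(T):=\Pr_\omega[T\subseteq T_\omega].$$

Set $k:=6d$ and $\epsilon:=\eta^2/200$, and define
$$\Xi_v:=\sum_{T\ne\emptyset}k^{|T|}\Big(\sum_{u\preceq v}p_u(T)\Big)^2.$$
Call $v$ *tame* if $\Xi_v\le\epsilon^2/16$.

**Claim 11.** *With probability at least $1-\eta/8$, every node visited is tame.*

*Proof.* Let $v_1,v_2,\dots$ be the nodes visited, and let $\omega_1,\omega_2,\dots$ be their outcomes. Fix $T\ne\emptyset$, and write $p_t:=p_{v_t}(T)$, with $p_t:=0$ once the run has ended.

Suppose $p_t>0$, so that the blocks of $T$ are free at $v_t$. All of Alice's outcomes from $v_t$ onward can be generated from one sample $x\sim\varphi_{v_t}$. The event $T\subseteq T_{\omega_s}$ occurs for at most one $s$, and only if $x$ points to all of $T$. So (7) gives $\mathbf E[\sum_{s\ge t}p_s\mid v_t]\le\theta^{|T|}$. It follows that
$$\mathbf E\Big(\sum_tp_t\Big)^2\le2\,\mathbf E\sum_tp_t\sum_{s\ge t}p_s\le2\theta^{|T|}\,\mathbf E\sum_tp_t=2\theta^{|T|}\Pr[\exists t\colon T\subseteq T_{\omega_t}].$$

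By Lemma 7, the union of the sets $T_{\omega_t}$ has at most $d$ cells. Multiply by $k^{|T|}$ and sum over $T$. The value of $\Xi$ at the last node visited then has expectation at most
$$2\big((1+k\theta)^d-1\big)\le4k\theta d=24\theta d^2.$$
Since $\Xi$ is nondecreasing along a path, Markov's inequality proves the claim for small enough $\theta d^2$. ∎

Now put $e_v(y):=|A_v(y)|+|A'_v(y)|$ and $E_v(y):=\sum_{u\preceq v}e_u(y)$.

**Claim 12.** *If $v$ is tame and $y$ is uniform, then $\Pr[E_v(y)>\epsilon]\le2^{-4d}$.*

*Proof.* The function $E_v$ is the maximum of at most $4^c$ polynomials $F=\sum_{u\preceq v}(\pm A_u\pm A'_u)$. By (2), each of them satisfies $\|F\|_k^2\le4\Xi_v\le\epsilon^2/4$. Hence $\Pr[F>\epsilon]\le2^{-k}$. A union bound gives $4^c2^{-6d}\le2^{-4d}$, because $c\le d$. ∎

To pass from $\psi_v$ to a uniform $y$, we use the weights
$$\ell_v(y):=Q(v)\,W_v\,\psi_v(y).$$

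**Claim 13.** *For every $y$, we have $\sum_{v\colon E_v(y)\le\epsilon}\ell_v(y)\,e_v(y)\le2\epsilon$.*

*Proof.* Fix $y$. The root has weight $1$. At Alice's turn, the child with outcome $\omega$ has weight $\ell_v\Pr[\omega]\,\Gamma_\omega(y)$. At Bob's turn, only the child consistent with $y$ can have nonzero weight, and that weight is $\ell_v$. In both cases, the children of $v$ have total weight at most $(1+A'_v)\,\ell_v\le\exp(e_v)\,\ell_v$.

Define $\ell'_v:=\ell_v\exp(-\sum_{u\prec v}e_u)$. The values of $\ell'$ at the children of $v$ sum to at most $\ell'_v$. So $\ell'_v$ is the probability of visiting $v$ in some random walk down the tree, which may stop early.

Along any path, the terms $e_v$ with $E_v\le\epsilon$ sum to at most $\epsilon$. Hence $\sum_{v\colon E_v\le\epsilon}\ell'_ve_v\le\epsilon$. For these nodes, $\ell_v\le\exp(\epsilon)\,\ell'_v\le2\ell'_v$. ∎

We now combine the claims. By (8) and $W_v\ge1/2$,
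$$\mathbf E\sum_{t\colon v_t\text{ tame}}(1-W_t)_+\ \le\ 2\sum_{v\text{ tame}}\mathbf E_y\big[\ell_v(y)\,|A_v(y)|\big],\tag{9}$$
where $y$ is uniform, and $W_t:=1$ for an unaffordable outcome. We split the sum on the right into two parts.

- **Pairs $(v,y)$ with $E_v(y)\le\epsilon$.** These contribute at most $2\epsilon$, by Claim 13.
- **Pairs with $E_v(y)>\epsilon$.** Identity (5) gives $\ell_v\le2^d\mu^n(X_v)$, and we also have $|A_v|\le2^d$. Nodes of equal depth that share Bob's bits have disjoint sets $X_v$, so $\sum_v\mu^n(X_v)\le2^c$. By Claim 12, these pairs contribute at most $2^{c+2d-4d}\le2^{-d}$. This is at most $\epsilon$, since $d\ge32/\eta$.

Thus (9) is at most $6\epsilon$. By Markov's inequality and Claim 11, the probability of aborting in step 4 is at most $24\epsilon/\eta+\eta/8\le\eta/4$. This proves Lemma 9 in case (a). ∎

### 4.3 The level inequality

We prove Lemma 5 by reducing to the cube through symmetrization, a standard device (see [O'D14, Chapter 10]).

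Draw $x^{+},x^{-}\sim\mu^J$ independently. For $\xi\in\{\pm1\}^J$, let $x^\xi$ take its $i$-th coordinate from $x^{\xi_i}$. Define the random function $F(\xi):=\varphi(x^\xi)$, and let $\bar F$ be its mean over $\xi$. Then $\mathbf E\bar F=1$.

Divide (3) by $\bar F$, reading $0/0$ as $0$, and take expectations. Since $0\le2/p-1\le1$, Jensen's inequality gives
$$\sum_Sd^{-|S|}\,\mathbf E\big[\hat F(S)^2/\bar F\big]\le4\,\mathbf E\big[\bar F^{2/p-1}\big]\le4.\tag{10}$$

Fix $S$, and condition on $\mathcal G:=(x^+_S,x^-_S)$. We have $\mathbf E[F(\xi)\mid\mathcal G]=\varphi_S(x^\xi_S)$. Therefore $\mathbf E[\bar F\mid\mathcal G]\le r^{|S|}$, and
$$Z:=\mathbf E[\hat F(S)\mid\mathcal G]=2^{-|S|}\sum_{\xi\in\{\pm1\}^S}\Big(\prod_{i\in S}\xi_i\Big)\varphi^{=S}(x^\xi_S).$$
The components $\varphi^{=T}$ with $T\subsetneq S$ drop out because each of them ignores some $\xi_i$.

The summands are pairwise orthogonal. Indeed, if $\xi_i\ne\xi'_i$, then $x_i^{\xi_i}$ occurs in only one of the two summands, and that summand has mean zero in it. So $\mathbf EZ^2=2^{-|S|}\|\varphi^{=S}\|_2^2$.

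Conditional Cauchy–Schwarz gives $Z^2\le r^{|S|}\,\mathbf E[\hat F(S)^2/\bar F\mid\mathcal G]$. Hence
$$\|\varphi^{=S}\|_2^2\le(2r)^{|S|}\,\mathbf E\big[\hat F(S)^2/\bar F\big].$$
Substituting into (10) proves the lemma. ∎

### 4.4 Balancing a gadget

We prove Lemma 3 in two steps.

**Removing biased rows and columns.** The rows whose mean exceeds $\sqrt\delta$ in magnitude have total mass at most $2\sqrt\delta$, and the same holds for columns. Delete them, and let $\mu_0,\nu_0$ be the conditioned distributions. For small $\delta$, every row and column now has mean of magnitude at most $\beta:=6\sqrt\delta$, and the discrepancy is at most $4\delta$.

The fourth power of the operator norm of $g$ is at most
$$\mathbf E\big[g(x,y)\,g(x,y')\,g(x',y)\,g(x',y')\big].$$
For fixed $x'$ and $y'$, this expectation is a signed sum of $\mathbf E[g1_A1_B]$ over four rectangles. It is therefore at most $16\delta$, and the operator norm is at most $2\delta^{1/4}$.

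**Making the balance exact.** Let $a(x)$, $b(y)$, and $\bar g$ be the row means, column means, and overall mean of $g$ under $\mu_0\times\nu_0$. Put
$$w:=1-g\cdot(a+b-\bar g).$$
Then $|w-1|\le3\beta$. Moreover, $wg=g-a-b+\bar g$ has mean zero in every row and every column.

For $s=\pm1$, it follows that $\mu_0\nu_0\,w\,(1+sg)/\mathbf Ew$ is a probability distribution supported on $g^{-1}(s)$. Its marginals $\mu$ and $\nu$ do not depend on $s$, and they are within factors $1\pm O(\beta)$ of $\mu_0$ and $\nu_0$.

Let $\Gamma_s$ be the density of this distribution with respect to $\mu\times\nu$. Its rows and columns have mean $1$, and $\Gamma_s=(1+sg)(1\pm O(\beta))\le3$. Finally, $K_s=sg\pm O(\beta)$ entrywise. So the norm of the source is at most $2\delta^{1/4}(1+O(\beta))+O(\beta)\le3\delta^{1/4}$. ∎

## 5 Applications and Limits

**Inner product.** The inner product gadget on $b$ bits has discrepancy at most $2^{-b/2}$ under the uniform distribution. Theorem 2 therefore gives
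$$\mathsf{BPP}^{\mathsf{cc}}(f\circ\mathrm{IP}_b^n)=\Theta(qb)\qquad\text{for all }b\ge50\log q+2C.$$
When $q$ is polylogarithmic in $n$, a gadget on $O(\log\log n)$ bits suffices. Earlier theorems needed $\Omega(\log n)$ bits.

**Index gadgets of every size.** Apply case (a) of Theorem 4 with $r=9$. Either the protocol is too long for (a) to hold, or (1) applies. So for every $f$ and every $m\ge2$,
$$\mathsf{BPP}^{\mathsf{cc}}(f\circ\mathrm{Ind}_m^n)\ge\Omega\big(\min\{q,\sqrt m\}\big).$$

**The quadratic barrier.** Our estimate of $L_v$ in Section 4.2 is tight. Take $M$ odd and $z=(+1)^n$. Let $X$ be the set where all of Alice's signs are $+1$, and let $Y$ be the set where every block of Bob has a positive sum. The uniform densities on $X$ and $Y$ are both $2$-dense and at most $2^n$. Yet
$$L=\big(1+\Theta(M^{-1/2})\big)^n,$$
which is far from $1$ when $M\ll n^2$.

A subquadratic gadget thus needs an analysis that does not require $L\approx1$ on every large dense rectangle. We leave open whether $m=q^{1+\varepsilon}$, or even a constant $m$, is enough.
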